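# Phase coexistence for the Φ⁴ equation in the full sub-critical regime

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the renormalised equation
$$(\partial_t-\Delta)\phi=\phi-\phi^3+\infty\phi+h+\varepsilon\xi$$
on $\mathbb R\times\mathbb R^d$, $d\ge3$, where $\xi$ is a stationary Gaussian noise of finite range and regularity $-3+\delta$. For $d\ge4$, every $\delta>0$ is allowed. In general no Gibbs measure is associated with this equation. We prove that, for an open and dense set of covariances and for small $\varepsilon$, it has two stationary solutions with magnetisations close to $+1$ and $-1$, uniformly in the ultraviolet cut-off. Unlike in equilibrium, both phases survive a non-zero field. They coexist for $|h|<\theta_*\varepsilon^2$, and this threshold is sharp to leading order whenever the spectral density is positive at the origin. The constant $\theta_*$ is given by an explicit formula. The proof combines a noise-induced drift of planar fronts, the a priori bound of Chandra, Moinat and Weber, and Toom's contour argument.

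## 1. Introduction

Regularity structures [Hai14, BHZ19, BCCH21] provide local solutions to the $\Phi^4$ equation when the noise has regularity $-3+\delta$. Chandra, Moinat and Weber [CMW23] proved, throughout this range, that a solution is controlled inside a cylinder by the noise near that cylinder, whatever its boundary values. Their estimate yields solutions on the whole of space-time. It leaves open whether boundary data sent to infinity can still select a phase.

For white noise in dimensions two and three, the answer comes from the invariant Gibbs measures. These have a phase transition [GJS75, FSS76, CGW22], and the dynamics is uniquely ergodic at high temperature [BDW25, DHYZ25]; see also [DG26] for a fractional model. The proofs of coexistence rest on energy estimates or reflection positivity. Neither is available for the coloured noises by which [CMW23] approaches dimension four. We know of no proof of coexistence in that setting, even for a smooth Gaussian noise.

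We consider
$$(\partial_t-\Delta)\phi=\phi-\phi^3+h+\varepsilon\xi+\text{counterterms}\tag{1.1}$$
under the following hypothesis. For $\zeta=(\omega,k)\in\mathbb R\times\mathbb R^d$, write $\langle\zeta\rangle=1+|\omega|^{1/2}+|k|$.

**Assumption 1.1.** Let $d\ge3$ and $\max\{0,\frac{4-d}6\}<\delta<\frac12$. The noise $\xi$ is centred, stationary and Gaussian. Its covariance $Q$ is a compactly supported distribution, and $\hat Q(\zeta)\lesssim\langle\zeta\rangle^{4-d-2\delta'}$ for some $\delta'>\delta$.

Then $\xi\in C^{-3+\delta}$ locally. Smooth finite-range noises are included, as is white noise in $d=3$. The restriction $\delta>1/6$ in $d=3$ ensures that the Wick cube has finite variance.

For each ultraviolet cut-off, (1.1) has a largest solution $\phi^+$ and a smallest solution $\phi^-$ on the whole of space-time. Both are stationary.

**Theorem 1.2** (Theorem 5.1 and Lemma 4.2 below). *There is a number $\theta_*=\theta_*(Q)\ge0$, positive for an open and dense set of covariances, with the following property. Let $h=\theta\varepsilon^2$. As $\varepsilon\to0$, uniformly over all sufficiently small cut-off scales:*

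1. *If $|\theta|<\theta_*$, then $\mathbb E\phi^+\to1$ and $\mathbb E\phi^-\to-1$.*
2. *If $|\theta|>\theta_*$ and $\hat Q(0)>0$, then both $\mathbb E\phi^+$ and $\mathbb E\phi^-$ tend to $\operatorname{sign}\theta$.*

Taking $h=0$ gives spontaneous symmetry breaking arbitrarily close to criticality. The theorem also applies to the $\Phi^4_3$ equation once an arbitrarily small multiple of a suitable smooth noise is added to the white noise. The perturbed equation has two phases in a non-zero field, which the Lee–Yang theorem forbids in equilibrium.

The result has limits. We have $\theta_*=0$ when the law of $\xi$ is invariant under $x\mapsto-x$, and in particular when $\xi$ is white in time. For these noises we do not decide coexistence at $h=0$. Part 2 asserts that there is only one sign of magnetisation; it does not assert uniqueness of the solution. The cut-off is removed along subsequences (Corollary 5.2).

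Several ideas in the proof have a history.

- Toom [Too80] proved stability for cellular automata that erase droplets in linear time. Bennett and Grinstein [BG85] explained the resulting coexistence on an open set of parameters, and [MST05] studies it non-rigorously for Langevin equations with anisotropic drift. Our contour lemma follows Gács [Gac21]. In (1.1) the deterministic part is isotropic and the noise is centred and additive. The erosion is produced by the noise itself.
- Second-order corrections to the speed of a noisy front have been computed in other settings; see for example [HH20]. Here the relevant quantity is the non-linear dependence of the correction on direction.
- Our barriers adapt those of Fife and McLeod [FM77]. Comparison at the regularised level, restarted from bounded data, was used for global existence in [ES26, SS26].

### 1.1 Conventions

Set $\mathcal L=\partial_t-\Delta$, and let $B_r$ be the spatial ball of radius $r$. The spaces $C^\alpha$ are parabolic Hölder spaces. For $\alpha<0$ they are defined with test functions supported in the past. Multiplication maps $C^\alpha\times C^\beta$ to $C^{\alpha\wedge\beta}$ if $\alpha+\beta>0$. After increasing $\delta$ slightly, we assume it is irrational.

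For a random field we write
$$[F]_\alpha=\sup_D\big(\mathbb E\|F\|^p_{C^\alpha(D)}\big)^{1/p},$$
the supremum being over unit cylinders. Estimates in these norms hold for all $p<\infty$, with a larger $p$ allowed on the right.

We replace $\xi$ by its convolution with a non-negative, compactly supported mollifier at scale $\kappa\le1$, and keep the name $\xi$. The mollified covariance is $Q_\kappa$. Unless stated otherwise, constants do not depend on $\kappa$, on $\varepsilon$, or on the direction of a front.

## 2. Overview

### 2.1 Droplets

Gaussian noise creates droplets of the opposite phase of every size. Curvature removes a droplet of radius $r$ at speed $1/r$, which is too slow to withstand any fixed error in the speed of a flat front. We use a mechanism that does not weaken as $r$ grows.

### 2.2 The speed of a front

A flat front with normal $n$ is displaced by the noise at order $\varepsilon$. If the noise is correlated in time, this displacement is correlated with the force that the front feels next. The plus phase therefore advances at a mean speed
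$$\varepsilon^2(\mathsf c(n)+\mathsf m\theta),$$
where $\mathsf m$ is a constant and $\mathsf c$ is an odd function.

A linear $\mathsf c$ merely translates droplets. If $\mathsf c$ is not linear and $\theta$ is small, there are half-spaces whose intersection shrinks at a constant rate. By oddness, this holds for both phases.

### 2.3 Barriers and large fields

We follow the front for a time $\varepsilon^{-3}$. Its second-order expansion serves as a barrier, and we compare with it after each short time step. The error of the expansion is bounded by Cauchy's estimate in the noise amplitude, so no tree of higher order has to be computed.

This argument needs the noise to be moderate in a finite window only. The bound of [CMW23] shields the window from whatever happens outside. We thus obtain a local rule that fails with very small probability, and Toom's argument applies.

### 2.4 Outline of paper

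Section 3 collects the results we use on the renormalised equation. Section 4 constructs the velocity and the correctors. Section 5 states the main theorem and derives it from a propagation estimate, which is proved in Section 6. Appendix A contains the contour lemma.

## 3. The renormalised equation

### 3.1 The model

Let $K$ be the usual compactly supported, non-anticipative truncation of the heat kernel, so that $\mathcal LK=\delta_0+\tilde K$ with $\tilde K\in C_c^\infty$. Put $X=K*\xi$ and $C_1=\mathbb EX^2$.

Consider the regularity structure generated by a symbol $\Xi$ of degree $-3+\delta$, an integration map $\mathcal I$, and products of at most three factors. Let $Z$ be the BPHZ model of $\xi$ [BHZ19]. We write $\|Z\|_D$ for the supremum of its norms over unit cylinders in a fixed-size neighbourhood of $D$.

Assumption 1.1 implies the spectral gap inequality required in [HS24]. It also implies that all trees other than those representing the noise have degree above $-(d+2)/2$. By the main theorem of [HS24], $Z$ converges as $\kappa\to0$, and for a unit cylinder $D$,
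$$\sup_\kappa\mathbb E\|Z\|_D^p<\infty\qquad\text{for all }p<\infty.\tag{3.1}$$

By [BCCH21] (see also [CMW23, Section 8]), the renormalised equation with a bounded forcing $f$ is
$$\mathcal L\phi=\phi-\phi^3+r_\varepsilon\phi+b_\varepsilon\cdot\nabla\phi+\varepsilon\xi+f.\tag{3.2}$$
Here $r_\varepsilon$ and $b_\varepsilon$ are even polynomials in $\varepsilon$ without constant term, whose coefficients depend on $\kappa$. Their $\varepsilon^2$ coefficients are $3C_1$ and $0$. Other counterterms would come from trees with an odd number of noises, and these have zero BPHZ constant. Equation (1.1) means (3.2) with $f=h$.

An *$f$-supersolution* is a classical function satisfying (3.2) with $\ge$. Since $\xi$ is smooth, the comparison principle holds on bounded cylinders.

Let $\mathcal W$ be the finite set of trees of degree below $-2$. Write $\#w$ for the number of noises in $w$, and $\Upsilon(w)$ for its coefficient in the perturbative expansion. As in [CMW23], set
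$$Y_\varepsilon=\sum_{w\in\mathcal W}\varepsilon^{\#w}\Upsilon(w)\,K*\boldsymbol\Pi w,\qquad v=\phi-Y_\varepsilon .$$
The field $Y_\varepsilon$ is centred, is odd in $\xi$, and depends on $\xi$ only within a bounded distance. It equals $\varepsilon X$ plus terms of degree at least three in $\varepsilon$.

### 3.2 Two analytic inputs

**Theorem 3.1** ([CMW23, Theorem 9.1 and Corollary 9.3]; see [CG25] for the formulation with Hairer's models). *Let $|\varepsilon|\le1$ and let $f\in[-1,1]$ be constant. Every solution of (3.2) in $D=(-1,0]\times B_1$ satisfies*
$$\sup_{(-1/4,0]\times B_{1/2}}|v|\le C(1+|\varepsilon|\|Z\|_D)^C .$$

The terms $\phi+f$ are covered because those results allow arbitrary finite renormalisation constants. Adding $-1/3$ and $-f$ to the constants of $\mathcal I(\Xi)^2$ and $\mathcal I(\Xi)^3$ produces exactly these terms. This changes the model norm by at most a constant factor [BHZ19, Section 6]. It changes $Y_\varepsilon$ by terms $K*\boldsymbol\Pi\sigma$ with $\sigma$ in a sector of regularity above $-2$, which are bounded functions.

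A supersolution dominates the solution with the same boundary data. Hence there is $M_0\ge3$ such that, when $|\varepsilon|\|Z\|_D\le1$, every $(-1)$-supersolution in $D$ satisfies
$$v(0,0)\ge-M_0 .\tag{3.3}$$

The second input is the standard local theory, with complex parameters.

**Lemma 3.2.** *For every $M$, the following holds for all sufficiently small $\tau>0$. Let $\rho\ge1$ and $N\ge1+\|Z\|_{[0,1]\times B_\rho}$. Let $\lambda\in\mathbb C$ satisfy $|\lambda|\le1/N$. Let $v_0$ (continuous) and $f$ be complex functions bounded by $M$.*

*Then there is a continuous $v$ on $[0,\tau]\times\overline{B}_\rho$, holomorphic in $(\lambda,v_0,f)$, such that*
$$v(0)=v_0,\qquad |v-e^{t\Delta}v_0|\le1,$$
*and $Y_\lambda+v$ solves (3.2), with amplitude $\lambda$, in $(0,\tau]\times B_\rho$.*

*Proof.* Dividing the noise by $N$ reduces us to a model of bounded norm and to $|\lambda|\le1$. Let $\mathbf Y=\sum_w\lambda^{\#w}\Upsilon(w)\mathcal I(w)$, and set
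$$F(V)=(\mathbf Y+V)-(\mathbf Y+V)^3+\lambda\Xi-\sum_{w\in\mathcal W}\lambda^{\#w}\Upsilon(w)w .$$
All terms of degree below $-2$ cancel.

Fix $\gamma\in(2-2\delta,2)$. By [Hai14, Proposition 6.12], $F$ is a locally Lipschitz polynomial map from function-like elements of $\mathcal D^{\gamma,0}$ to $\mathcal D^{\gamma-2+2\delta,-2+\nu}$, for some $\nu>0$. It takes values in a sector of regularity above $-2$.

Let $\vartheta$ be a smooth cut-off equal to one near $\overline B_\rho$. We solve
$$V=\mathcal P(\mathbf 1_{t>0}\vartheta F(V))+V_0$$
near the support of $\vartheta$, where $\mathcal P$ is integration against the heat kernel. The term $V_0$ is the Taylor lift of the solution of the heat equation with initial value $v_0$ and bounded source
$$f-\vartheta\sum_w\lambda^{\#w}\Upsilon(w)\tilde K*\boldsymbol\Pi w .$$

By [Hai14, Theorem 7.1 and Lemma 7.3], integration gains a positive power of $\tau$. These bounds are local in space, apart from the Gaussian tail of the heat kernel, so they are uniform in $\rho$. For small $\tau$ the map is a contraction, and its fixed point differs from the lift of $e^{t\Delta}v_0$ by at most one.

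The Picard iterates are polynomials in the parameters, so their limit is holomorphic. Where $\vartheta=1$, the pointwise identification of the renormalised non-linearity in [BCCH21] gives (3.2). ∎

### 3.3 Extremal solutions

Let $f=h\in[-1,1]$ and $\mathcal C_L=(-L^2,L^2)\times B_L$. Let $\phi^L$ be the increasing limit of the solutions in $\mathcal C_L$ whose constant boundary data tend to $+\infty$.

By Theorem 3.1 and interior regularity, $\phi^L$ is a solution. By comparison, it decreases as $L\to\infty$. Its limit $\phi^+$ is the largest solution on $\mathbb R^{1+d}$. Define $\phi^-$ in the same way from below.

The fields $\phi^\pm$ are measurable, translation-equivariant functions of $\xi$, so they are stationary and mixing. The remainders $v^\pm=\phi^\pm-Y_\varepsilon$ have moments of all orders, locally in the supremum norm, uniformly in $\kappa$ and $|\varepsilon|\le1$.

## 4. The velocity of a front

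Fix a unit vector $n$. Write $x=zn+y$ and $k=k_nn+k_\perp$, with $y,k_\perp\perp n$. Put
$$U(z)=\tanh(z/\sqrt2),\qquad H=-\partial_z^2+3U^2-1,\qquad \mathcal L_U=\partial_t-\Delta_y+H .$$
The spectrum of $H$ is $\{0,\frac32\}\cup[2,\infty)$, and $HU'=0$. Define
$$\pi g=\|U'\|_2^{-2}\int U'g\,dz,\qquad \mathsf Pg=U'\pi g,\qquad \mathsf m=\pi1=2\|U'\|_2^{-2}.$$

We have $H=H_0-W$, where $H_0=-\partial_z^2+2$ and $W=3(1-U^2)$. Multiplication by $W$ maps $L^\infty$ into $L^2\cap L^\infty$. Duhamel's formula and the spectral gap therefore give
$$\|e^{-tH}(1-\mathsf P)\|_{L^\infty\to L^\infty}\lesssim e^{-t}.\tag{4.1}$$

### 4.1 Definition of the velocity

Let $s=i\omega+|k_\perp|^2$ and $\mu\in[0,1]$. For $s\ne0$, let $u=u_\mu$ be the bounded solution of
$$(s+H+\mu\mathsf P)u=(1+\mu\hat K(\zeta)\mathsf P)e^{ik_nz}.\tag{4.2}$$
Set
$$\Gamma_\mu(\zeta;n)=-\frac3{\|U'\|_2^2}\int UU'|u_\mu|^2\,dz,\qquad \mathsf c(n)=\int\Gamma_0(\zeta;n)\hat Q(\zeta)\frac{d\zeta}{(2\pi)^{d+1}},\tag{4.3}$$
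and
$$\theta_*=\mathsf m^{-1}\min_{b\in\mathbb R^d}\max_{|n|=1}|\mathsf c(n)-b\cdot n|.\tag{4.4}$$
Define $\mathsf c_{\mu,\kappa}$ as in (4.3), with $\Gamma_\mu$ and $\hat Q_\kappa$ in place of $\Gamma_0$ and $\hat Q$.

**Lemma 4.1.** *The integrals converge absolutely. The function $\mathsf c$ is continuous and odd, and $\mathsf c_{\mu,\kappa}\to\mathsf c$ uniformly in $n$ as $(\mu,\kappa)\to0$. If $\hat Q$ is even in $k$, then $\mathsf c=0$.*

*Proof.* Let $u_{\rm f}=e^{ik_nz}/(i\omega+|k|^2+2)$. Then
$$u=u_{\rm f}+\alpha U'+\tilde u,\qquad |\alpha|\lesssim\frac{\langle\zeta\rangle^{-2}}{|s+\mu|},\qquad\|\tilde u\|_2\lesssim\langle\zeta\rangle^{-4},\tag{4.5}$$
where $\tilde u=(s+H)^{-1}(1-\mathsf P)Wu_{\rm f}$.

The bound on $\alpha$ follows by projecting (4.2) and using $|\hat K|\lesssim\langle\zeta\rangle^{-2}$. For $\tilde u$, note that $\operatorname{Re}s\ge0$. So $(s+H)^{-1}(1-\mathsf P)$ has norm $O((1+|s|)^{-1})$ on $L^2$, and it is bounded from $H^{-2}$ to $L^2$. Finally, $\|We^{ik_nz}\|_{H^{-2}}\lesssim(1+|k_n|)^{-2}$.

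Since $UU'$ is odd, the terms $|u_{\rm f}|^2$ and $|\alpha|^2U'^2$ do not contribute to $\Gamma_\mu$. Hence
$$|\Gamma_\mu|\lesssim\langle\zeta\rangle^{-6}+\langle\zeta\rangle^{-4}|s|^{-1}.\tag{4.6}$$
With $\zeta_\perp=(\omega,k_\perp)$, we also have
$$\int\langle\zeta\rangle^{-4}\langle\zeta\rangle^{4-d-2\delta}\,dk_n\lesssim F(\zeta_\perp):=\langle\zeta_\perp\rangle^{1-d-2\delta}.\tag{4.7}$$
The parabolic dimensions of $\zeta$ and $\zeta_\perp$ are $d+2$ and $d+1$. So the right side of (4.6) is integrable against $\langle\zeta\rangle^{4-d-2\delta}$.

Dominated convergence, in coordinates adapted to $n$, gives the continuity and the uniform convergence. The substitution $z\mapsto-z$ shows that $\Gamma_0$ is odd in $k_n$, which gives the remaining claims. ∎

**Lemma 4.2.** *Equip the covariances satisfying Assumption 1.1 with the norm $\sup|\hat Q|\langle\zeta\rangle^{d-4+2\delta}$. Then $\{\theta_*>0\}$ is open and dense.*

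*More precisely, there is a smooth finite-range G.aussian noise $\xi'$ with the following property. For every admissible $\xi$ independent of $\xi'$, the noise $\xi+r\xi'$ has $\theta_*>0$ for all but at most one $r\ge0$.*

*Proof.* Openness follows from (4.6).

Now let $\mu=0$ and $|\zeta|\le1$, and write $\widehat{U'}(k_n)=\int U'e^{ik_nz}dz$, which is real. Then
$$u=\frac{\widehat{U'}(k_n)}{\|U'\|_2^2\,s}U'+u^\perp,$$
with $u^\perp$ bounded in $L^\infty+L^2$. Differentiating $HU'=0$ gives $HU''=-6UU'^2$. Therefore
$$\int UU'^2u^\perp=-\frac16\int U''(e^{ik_nz}-su^\perp)=\frac{ik_n}6\widehat{U'}(k_n)+O(|s|),$$
and so
$$\Gamma_0=\frac{\widehat{U'}(k_n)^2}{\|U'\|_2^4}\,\frac{k_n\omega}{\omega^2+|k_\perp|^4}+O(1).$$

Choose $n_1=e_1$ and $n_{2,3}=-\frac12e_1\pm\frac{\sqrt3}2e_2$, which sum to zero. For $\zeta_\lambda=(\lambda^2,\lambda e_1)$,
$$\lim_{\lambda\to0}\lambda\sum_j\Gamma_0(\zeta_\lambda;n_j)=\mathsf m^2\Big(1-\frac1{1+9/16}\Big)\ne0 .$$
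Fix a point $(\omega_0,k_0)=\zeta_\lambda$ at which the sum is non-zero.

Let $\xi'$ be white noise convolved with $\cos(\omega_0t+k_0\cdot x)\varrho(t/L,x/L)$, where $0\ne\varrho\in C_c^\infty$ is real. As $L\to\infty$, its normalised spectral measure concentrates at $\pm(\omega_0,k_0)$, with rapidly decaying tails. The function $\Gamma_0$ is even in $\zeta$, continuous where $\omega\neq0$, and satisfies (4.6). Thus $\sum_j\mathsf c(n_j)\ne0$ for the noise $\xi'$ when $L$ is large.

For $\xi+r\xi'$ this sum is a non-constant affine function of $r^2$. It vanishes whenever $\mathsf c$ is linear. ∎

### 4.2 Correctors

For $0<\mu\le\frac12$, let
$$Gg=\int_0^\infty e^{r\Delta_y}e^{-r(H+\mu\mathsf P)}g(t-r)\,dr$$
be the stationary inverse of $\mathcal L_U+\mu\mathsf P$. The small parameter $\mu$ damps the translation mode. Define
$$v_1=G\big(-\tilde K*\xi-(3U^2-1)X\big),\qquad\phi_1=X+v_1,$$
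$$g_2=-3U(\phi_1^2-C_1),\qquad v_2=G(g_2-\mathsf c_{\mu,\kappa}U').$$
These fields satisfy
$$\mathcal L_U\phi_1=\xi-\mu\mathsf Pv_1,\qquad\mathcal L_Uv_2=g_2-\mathsf c_{\mu,\kappa}U'-\mu\mathsf Pv_2.\tag{4.8}$$
The response of $\phi_1$ to a Fourier mode of $\xi$ is given by (4.2). In particular, $\mathbb E\pi g_2=\mathsf c_{\mu,\kappa}$.

A superscript $a$ indicates that $U$ has been replaced by $U^a=U(\cdot+a)$ throughout, the noise being unchanged. By stationarity, $\mathsf c_{\mu,\kappa}$ does not depend on $a$.

**Lemma 4.3.** *With $\mathsf L=\log(1/\mu)$, uniformly in $a$, $n$ and $\kappa$,*
$$[v_1^a]_{1+\delta}+[\partial_av_1^a]_{1+\delta}\lesssim\mathsf L,\qquad[v_2^a]_{2\delta}\lesssim\mathsf L^2,\qquad[\partial_av_2^a]_{2\delta}\lesssim\mu^{-1}\mathsf L^2 .$$

*Proof.* **Step 1: bounds on $G$.** Let $\alpha\in(-2,0)\setminus\{-1\}$. Decompose
$$Gg=G^\perp g+U'\,(P_\mu*\pi g),$$
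where $P_\mu$ is the kernel of $(\partial_t-\Delta_y+\mu)^{-1}$. For the first part,
$$G^\perp g=(1-\mathsf P)K*g-G^\perp\big(\tilde K*g+(3U^2-1)K*g\big).$$
The first term is controlled by the Schauder estimate. In the second term the argument of $G^\perp$ is a function. By (4.1) and Minkowski's inequality, this term has bounded pointwise moments. Interior $L^p$ regularity then bounds it in every Hölder space of order below two. Thus $[G^\perp g]_{\alpha+2}\lesssim[g]_\alpha$.

Split $P_\mu=P^<+P^>$ smoothly at unit scale. The Schauder estimate applies to $P^<$. The kernel $P^>$ is smooth, and its local $C^j$ norms, summed over unit boxes, are $O(\mu^{-1})$. Consequently,
$$[Gg]_{\alpha+2}\lesssim\mu^{-1}[g]_\alpha.\tag{4.9}$$

Since $d\ge3$, we also have, for every $j$,
$$\|P^>\|_{H^j}^2\lesssim1+\int_1^\infty t^{-(d-1)/2}e^{-2\mu t}dt\lesssim\mathsf L .$$
Suppose that $\pi g$ is centred and stationary in $(t,y)$, lies in the first or second Wiener chaos, and has spectral density at most $A^2\langle\zeta_\perp\rangle^C$. Then every derivative of $P^>*\pi g$ has variance $O(A^2\mathsf L)$. Hypercontractivity and Sobolev embedding give
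$$[Gg]_{\alpha+2}\lesssim[g]_\alpha+A\sqrt{\mathsf L}.\tag{4.10}$$

**Step 2: the correctors.** By (3.1), $[X]_{-1+\delta}+[X^2-C_1]_{-2+2\delta}\lesssim1$. So (4.10), with $A\lesssim1$, bounds $v_1$. The product $Xv_1$ is classical, and hence
$$[\phi_1^2-C_1]_{-2+2\delta}\lesssim\mathsf L^2.$$

For two frequencies $\zeta_1,\zeta_2$, let $u_1,u_2$ be the corresponding solutions of (4.2). By (4.5) and $\int UU'^3=0$,
$$\Big|\int UU'u_1u_2\,dz\Big|\lesssim\langle\zeta_1\rangle^{-2}\langle\zeta_2\rangle^{-2}\big(1+|s_1+\mu|^{-1}+|s_2+\mu|^{-1}\big).$$
By Wick's formula and (4.7), the spectral density of $\pi g_2-\mathsf c_{\mu,\kappa}$ is bounded by a multiple of
$$F*F+F*\big(F|s+\mu|^{-2}\big).$$
For $d\ge3$ we have $F\in L^2\cap L^\infty$ and $\int F|s+\mu|^{-2}\lesssim\mathsf L$. The density is therefore $O(\mathsf L)$, and (4.10) bounds $v_2$.

**Step 3: dependence on $a$.** Omitting superscripts,
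$$(\mathcal L_U+\mu\mathsf P)\partial_av_1=-6UU'\phi_1-\mu(\partial_a\mathsf P)v_1 .$$
The Gaussian field $\pi(UU'\phi_1)$ has spectral density $O(F)$, because the $\alpha$ term in (4.5) again drops out by parity. Apply (4.10) to the first source and (4.9) to the second.

Finally,
$$(\mathcal L_U+\mu\mathsf P)\partial_av_2=-(6UU'+\mu\partial_a\mathsf P)v_2-3U'(\phi_1^2-C_1)-6U\phi_1\partial_av_1-\mathsf c_{\mu,\kappa}U''.$$
The right side is $O(\mathsf L^2)$ in the norm $[\cdot]_{-2+2\delta}$, so (4.9) applies. ∎

We also need a deterministic corrector. Since $\pi(\mathsf mU'-1)=0$, the bound (4.1) provides a smooth $\chi$, bounded with all its derivatives, such that
$$H\chi=\mathsf mU'-1.\tag{4.11}$$
It tends to $-\frac12$ at $\pm\infty$. Subtracting a large multiple of $U'$, we arrange that $\chi\le-\frac14$.

## 5. Main result

### 5.1 Statement of main theorem

**Theorem 5.1.** *Let Assumption 1.1 hold, and let $h=\theta\varepsilon^2$.*

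*(i) If $\theta>-\theta_*$, there is $\kappa_0>0$ such that*
$$\lim_{\varepsilon\to0}\ \sup_{\kappa\le\kappa_0}\mathbb E|v^+(0)-1|=0 .$$

*(ii) If $\theta>\theta_*$ and $\hat Q(0)>0$, the same conclusion holds for $v^-$.*

The symmetry $(\phi,\xi,h)\mapsto(-\phi,-\xi,-h)$ gives the mirror statements. Since $\mathbb EY_\varepsilon=0$, Theorem 1.2 follows.

**Corollary 5.2.** *Suppose $\theta_*>0$, and let $0\le\theta<\theta_*$ and $\eta>0$. For all sufficiently small $\varepsilon$ and all $|h|\le\theta\varepsilon^2$, the laws of $(\xi,\phi^+,\phi^-)$ are tight in the space of distributions as $\kappa\to0$. Every limit point is stationary and satisfies*
$$\phi^+\ge\phi^-,\qquad|\mathbb E\phi^\pm\mp1|\le\eta .$$

*Proof.* The fields $\phi^\pm$ increase with $h$, so it suffices to estimate their means at $h=\pm\theta\varepsilon^2$. This is done by Theorem 5.1. The field $Y_\varepsilon$ converges with all moments, and $v^\pm$ have uniform local moments. This gives tightness and uniform integrability. ∎

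### 5.2 Proof of Theorem 5.1

Let $\tau$ be the constant time step chosen in Section 6.1, and set
$$T=\tau\lceil\varepsilon^{-3}/\tau\rceil,\qquad R=\varepsilon^{-5}.$$
The following proposition is proved in Section 6.

**Proposition 5.3.** *Fix $\theta\in\mathbb R$ and $\sigma>0$, and put*
$$\mathsf u(n)=\varepsilon^{-1}(\mathsf c(n)+\mathsf m\theta-\sigma).$$
*There is $\kappa_0>0$ with the following property. Let $\eta>0$ be sufficiently small, let $q<\infty$, and then let $\varepsilon$ be sufficiently small.*

*For every $\kappa\le\kappa_0$ and every unit vector $n$, there is an event $E_n$, depending only on the noise in $[-2T,2T]\times B_{3R}$, with $\mathbb P(E_n^c)\le\varepsilon^q$. On $E_n$, every $\theta\varepsilon^2$-supersolution in $[-T,T]\times B_{2R}$ satisfies:*

*(a) $v(0,\cdot)\ge-1-\eta$ on $B_R$.*

*(b) If it is also a $1$-supersolution, then $v(T,\cdot)\ge1-\eta$ on $B_d$.*

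*(c) If $v(0,\cdot)\ge1-\eta$ on $B_R\cap\{n\cdot x\ge\mathsf u(n)\}$, then $v(T,\cdot)\ge1-\eta$ on $B_d$.*

By the mirror image of (a), $\mathbb P(v^\pm(0)>1+\eta)\to0$. The second moments of $v^\pm(0)$ are uniformly bounded. So it suffices to show, for each small $\eta$, that the relevant remainder is at least $1-\eta$ at the origin with probability tending to one.

To the site $(k,x)\in\mathbb Z^{1+d}$ we attach the translates of the events $E_n$ by $((k-1)T,x)$. Its *window* is the corresponding translate of $[-T,T]\times B_{2R}$. Events attached to sites at mutual sup-distance greater than $7R$ are independent.

**Proof of (i).** Since $\mathsf c$ is odd, the absolute value in (4.4) can be dropped. By the minimax theorem, $\mathsf m\theta_*$ is the maximum of $\int\mathsf c\,d\lambda$ over probability measures $\lambda$ on the sphere with mean zero. By Carathéodory's theorem, there are finitely many directions $n_1,\dots,n_J$ and weights $\lambda_j>0$ with
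$$\sum_j\lambda_j=1,\qquad\sum_j\lambda_jn_j=0,\qquad\sum_j\lambda_j\mathsf c(n_j)=\mathsf m\theta_* .$$
Choose $\sigma=\mathsf m(\theta+\theta_*)/2$. Then
$$\bar u:=\sum_j\lambda_j(\mathsf u(n_j)-d)=\sigma/\varepsilon-d .$$

Fix $L$. Let $f\ge h$ be smooth, equal to $h$ on $\mathcal C_L$ and to $1$ outside $\mathcal C_{L+1}$. Let $\phi$ solve (3.2) with this forcing in a much larger cylinder, with zero boundary data.

Call $(k,x)$ a *defect* if $v(kT,\cdot)<1-\eta$ somewhere in the unit cube centred at $x$. Call it *bad* if one of the attached events $E_{n_1},\dots,E_{n_J}$ fails.

By (c), a defect $(k,x)$ that is not bad has, for each $j$, a parent defect $(k-1,x^j)$ with
$$|x^j-x|\le2R,\qquad n_j\cdot(x^j-x)\ge\mathsf u(n_j)-d .$$
By (b), the window of such a defect meets $\mathcal C_{L+1}$. So if the origin is a defect, it has finitely many ancestors, and their windows lie in the domain of $\phi$.

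The linear forms
$$\ell_j(k,x)=\lambda_j\big(n_j\cdot x+k(\mathsf u(n_j)-d-\bar u)\big)$$
sum to zero. Passing to the $j$-th parent increases $\ell_j$ by at least $\lambda_j\bar u$, which exceeds one for small $\varepsilon$.

Apply Lemma A.1 with $\Lambda=2R$. It gives a connected graph through the origin containing $m\ge1$ bad sites, with total edge length at most $20R^2m$.

Select a maximal subset of these bad sites with mutual distances greater than $7R$. Its cardinality is $m'\ge m/(15R)^{d+1}$. A depth-first tour of the graph lists these sites in a sequence which, started at the origin, has total length at most $Dm'$, where $D=R^{d+4}$. The number of such sequences is at most
$$e^{m'}\Big(\sum_{p\in\mathbb Z^{1+d}}e^{-|p|_\infty/D}\Big)^{m'}\le(CD^{d+1})^{m'} .$$
By independence,
$$\mathbb P(v(0)<1-\eta)\le\sum_{m'\ge1}(CD^{d+1}J\varepsilon^q)^{m'} .$$
For $q$ large this tends to zero with $\varepsilon$, uniformly in $L$ and $\kappa$. Since $\phi\le\phi^L$ in $\mathcal C_L$ and $\phi^L\downarrow\phi^+$, the same bound holds for $v^+$.

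**Proof of (ii).** Fix $\theta'\in(\theta_*,\theta)$, and use Proposition 5.3 with $\theta'$ and $\sigma=\mathsf m(\theta'-\theta_*)/2$. Let $b$ be a minimiser in (4.4). Then
$$\mathsf u(n)\ge\varepsilon^{-1}(b\cdot n+\sigma)\qquad\text{for all }n .$$

*Growth of a ball.* Suppose that an entire $\theta'\varepsilon^2$-supersolution has $v\ge1-\eta$ on $x_0+B_r$ at time $kT$, where $r\ge R^3$. Take $x\in\mathbb Z^d$, put $x'=x+b/\varepsilon$, and assume $D:=|x'-x_0|\le r+d$. Let $n$ point from $x'$ to $x_0$, chosen arbitrarily if they coincide.

Every point $y$ of the half-ball required in (c) at $x$ satisfies $|y-x'|\le2R$ and $n\cdot(y-x')\ge\sigma/\varepsilon$. If $D\le r-2R$, then $y\in x_0+B_r$. Otherwise $D\ge r/2$, and for small $\varepsilon$,
$$|y-x_0|^2\le(r+d)^2-r\sigma/\varepsilon+4R^2<r^2 .$$
So if the attached events hold at these sites, then $v\ge1-\eta$ at time $(k+1)T$ on the ball of radius $r+1$ centred at $x_0-b/\varepsilon$.

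*Comparison with percolation.* Let $r_0=\lceil R^3\rceil$. For $i+j$ even, block $(i,j)$ is the ball of radius $r_0$ centred at $jr_0e_1-ir_0b/\varepsilon$, at time $ir_0T$. Say that a block is *plus* if $v\ge1-\eta$ on it.

Call block $(i,j)$ *open* if all the events needed to repeat the growth step $r_0$ times from it occur. If it is open and plus, then both blocks $(i+1,j\pm1)$ are plus. Only polynomially many events in $1/\varepsilon$ are involved, so a block is open with probability $1-o(1)$. The range of dependence between blocks is bounded independently of $\varepsilon$.

By [LSS97], the open blocks dominate Bernoulli percolation with parameter $1-o(1)$. By the contour estimate for oriented percolation [Dur84], there is an open path from $(0,0)$ to $(2i,0)$ with probability $1-o(1)$, uniformly in $i$.

*Nucleation.* Fix $\varepsilon$ and $\kappa$. Let $0\le\varphi\in C_c^\infty$ equal one near the origin, and set
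$$g=\frac3{\varepsilon\hat Q(0)}\,Q_\kappa*\varphi(\cdot/L).$$
This is a compactly supported Cameron–Martin direction for $\xi$, and $\varepsilon g-3\varphi(\cdot/L)\to0$ uniformly as $L\to\infty$. For large $L$, the forcing $h+\varepsilon g$ is therefore at least $\theta'\varepsilon^2$ everywhere, and at least $1$ on $[-2T,0]\times B_{2r_0}$.

The minimal solution for the noise $\xi+g$ solves the equation for $\xi$ with this forcing. By (b), block $(0,0)$ is plus for it with probability $1-o(1)$.

Let $p_i$ be the centre of block $(2i,0)$. For large $i$, the shift by $g$ does not affect $Y_\varepsilon(p_i)$. Hence
$$\liminf_{i\to\infty}\mathbb P\big(v^-[\xi+g](p_i)\ge1-\eta\big)\ge1-o(1),$$
where the $o(1)$ is uniform in $\kappa$.

The probability on the left equals $\mathbb E[\mathcal R\,\mathbf 1\{v^-(p_i)\ge1-\eta\}]$, where $\mathcal R$ is the Cameron–Martin density. By mixing, it converges to $\mathbb P(v^-(0)\ge1-\eta)$. This proves (ii). ∎

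## 6. Proof of the intermediate results

### 6.1 One time step

Set $M=M_0+3$. Fix $\tau\le1$ so small that Lemma 3.2 applies and that, up to time $\tau$, the heat kernel has mass at most $1/(2M)$ outside $B_1$.

**Lemma 6.1.** *There is $C$ such that the following holds. Let $\rho\ge C$, $N\ge1+\|Z\|_{[-1,1]\times B_\rho}$, $\varepsilon N\le\frac12$ and $|h|\le1$. Let $\phi$ be an $h$-supersolution in $[-1,\tau]\times B_{\rho+1}$.*

*(a) Let $\psi_0(t)$ solve $\dot\psi_0=\psi_0-\psi_0^3+f_0$, where $f_0\in[-1,h]$ and $|\psi_0(0)|\le M_0$. If $v(0,\cdot)\ge\psi_0(0)$ on $B_\rho$, then*
$$v(\tau,0)\ge\psi_0(\tau)-C(\varepsilon N+e^{-\rho/C}).$$

*(b) Let $\psi_0=U^a$. Let $\psi_1,\psi_2,f_1,f_2$ be smooth and satisfy, on $[0,\tau]\times B_\rho$,*
$$\mathcal L_{U^a}\psi_1=\xi+f_1,\qquad\mathcal L_{U^a}\psi_2=-3\psi_0(\psi_1^2-C_1)+f_2,\qquad\varepsilon f_1+\varepsilon^2f_2\le h,$$
$$\|f_1\|_\infty\le N,\qquad\|\psi_2\|_\infty+\|f_2\|_\infty\le N^2 .$$
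*Assume also that $\|\psi_1-X\|_{C^{1+\delta}}\le N$ on $[-1,\tau]\times B_\rho$. Put*
$$\Psi_\lambda=\psi_0+\lambda(\psi_1-X)+\lambda^2\psi_2.$$
*If $v(0,\cdot)\ge\Psi_\varepsilon(0,\cdot)$ on $B_\rho$, then*
$$v(\tau,0)\ge\Psi_\varepsilon(\tau,0)-C\big((\varepsilon N)^3+e^{-\rho/C}\big).$$

*Proof.* We prove (b). Let $0\le\vartheta\le1$ be smooth, equal to one on $B_{\rho-2}$ and to zero outside $B_{\rho-1}$. For $|\lambda|\le1/N$, let $v_\lambda$ be given by Lemma 3.2 with data
$$v_0=\vartheta\Psi_\lambda(0,\cdot)-(1-\vartheta)M,\qquad f=(\lambda f_1+\lambda^2f_2)\mathbf 1_{B_\rho}.$$

By our choice of $\tau$, we have $v_\varepsilon\le-M+2\le-M_0$ on the lateral boundary. By (3.3), $v\ge-M_0$ throughout $[0,\tau]\times\overline B_\rho$. The initial data and the forcings are also ordered. Comparison gives $v\ge v_\varepsilon$.

The map $\lambda\mapsto v_\lambda$ is holomorphic and bounded on the disc of radius $1/N$. Its Taylor coefficients therefore satisfy
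$$|v^{(j)}|\lesssim N^j,\qquad\Big|v_\varepsilon-\sum_{j\le2}\varepsilon^jv^{(j)}\Big|\lesssim(\varepsilon N)^3.\tag{6.1}$$

Put $\tilde\psi_0=v^{(0)}$, $\tilde\psi_1=X+v^{(1)}$ and $\tilde\psi_2=v^{(2)}$. Let $w_j=\tilde\psi_j-\psi_j$. On $B_{\rho-2}$ these differences vanish initially, and we extend them by zero to negative times. They satisfy $|w_j|\lesssim N^j$.

Expanding (3.2) in $\lambda$, with $A=3\tilde\psi_0^2-1$ and $A'=3(\tilde\psi_0^2-\psi_0^2)$, we obtain
$$\begin{aligned}
\mathcal Lw_0&=(1-3\psi_0^2-3\psi_0w_0-w_0^2)w_0,\\
(\mathcal L+A)w_1&=-A'\psi_1,\\
(\mathcal L+A)w_2&=-A'\psi_2-3w_0(\psi_1^2-C_1)-3\tilde\psi_0w_1(2\psi_1+w_1).
\end{aligned}$$

Consider a bounded solution of a heat equation with bounded potential and zero initial data. At distance $r$ from the lateral boundary, it is bounded by $Ce^{-r}$ times its supremum, by comparison with multiples of $e^{Ct}\sum_i\cosh(\sqrt d\,x_i)$. Together with interior regularity, this shows that $w_0$ and its derivatives are $O(e^{-\rho/C})$ on $B_{3\rho/4}$.

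Our hypotheses give $\|\psi_1\|_{C^{-1+\delta}}\lesssim N$ and $\|\psi_1^2-C_1\|_{C^{-2+2\delta}}\lesssim N^2$. So the source in the second equation is $O(Ne^{-\rho/C})$ in $C^{-1+\delta}$. Subtract a particular solution given by the Schauder estimate, and apply the preceding decay to the rest. This yields
$$\|w_1\|_{C^{1+\delta}}\lesssim Ne^{-\rho/C}\qquad\text{on }B_{\rho/2}.$$

The source in the third equation is then $O(N^2e^{-\rho/C})$ in $C^{-2+2\delta}$. The same argument gives $|w_2(\tau,0)|\lesssim N^2e^{-\rho/C}$. Combining these bounds with (6.1) proves (b).

For (a), take $\Psi_\lambda=\psi_0$ and forcing $f_0$, and stop the Taylor expansion at order zero. ∎

### 6.2 Proof of Proposition 5.3

Set
$$N=\varepsilon^{-1/10},\qquad\mu=\varepsilon^{3/2},\qquad\rho=\varepsilon^{-1},\qquad t_k=k\tau .$$
By Lemma 4.1, choose $\kappa_0$ so that $|\mathsf c_{\mu,\kappa}-\mathsf c|\le\sigma/3$ for $\kappa\le\kappa_0$ and small $\varepsilon$.

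**Step 1: the barrier.** Let $c_0=(1-e^{-2\tau})/2$, and choose $c_1\in(0,1)$ with $3c_1\|\chi\|_\infty\le c_0/2$. Define the deterministic sequences
$$\beta_k=\max\Big\{4\eta(1-c_1)^k,\ \frac{\sigma\varepsilon^2}{9\mathsf m}\Big\},\qquad\gamma_k=3\beta_k-\theta\varepsilon^2,$$
$$\nu_k=\varepsilon^2\mathsf c_{\mu,\kappa}-\mathsf m\gamma_k,\qquad a_{k+1}=a_k+\tau\nu_k .$$
The initial value is $a_0=-\mathsf u(n)-C_\eta$, where $U(-C_\eta)=-1+\eta$. The barrier at time $t_k$ is
$$\mathcal B_k=U^{a_k}+\varepsilon v_1^{a_k}(t_k)+\varepsilon^2v_2^{a_k}(t_k)+\gamma_k\chi^{a_k}.$$

**Step 2: the good event.** Let $E$ be the event that $1+\|Z\|\le N$ on $[-2T,2T]\times B_{3R}$, and that the following hold there for all $k\le T/\tau$:
$$\|v_1^{a_k}\|_{C^{1+\delta}}+|\mathsf P^{a_k}v_1^{a_k}|\le N,\qquad|v_2^{a_k}|+|\mathsf P^{a_k}v_2^{a_k}|\le N^2,$$
$$|v_1^{a_{k+1}}-v_1^{a_k}|\le N|\nu_k|,\qquad|v_2^{a_{k+1}}-v_2^{a_k}|\le\mu^{-1}N^2|\nu_k| .$$
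The number of indices and unit cylinders involved is polynomial in $1/\varepsilon$. By (3.1), Lemma 4.3 and Markov's inequality, $\mathbb P(E^c)\le\varepsilon^q$ for small $\varepsilon$.

We prove (a)–(c) on $E$. The event $E$ is not local, but these conclusions depend only on the noise in $[-2T,2T]\times B_{3R}$. Let $\mathcal F$ be the $\sigma$-algebra generated by that noise. The conclusions then hold almost surely on
$$E_n=\{\mathbb P(E\mid\mathcal F)>0\},$$
which is local and has probability at least $\mathbb P(E)$.

**Step 3: parts (a) and (b).** By (3.3), $v\ge-M_0$ away from the boundary of the cylinder.

The solution of $\dot\psi=\psi-\psi^3-\eta$ started at $-M_0$ converges to $-1-\eta/2+O(\eta^2)$. With forcing $1$ in place of $-\eta$, it converges to a number greater than one.

In each case a number of steps depending only on $\eta$ suffices to pass the required level. Iterating Lemma 6.1(a) over these steps incurs a total error $o(1)$. This proves (a) and (b).

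**Step 4: propagation of the barrier.** Under the hypothesis of (c), we claim that
$$v(t_k,\cdot)\ge\mathcal B_k\quad\text{on }B_{R-k\rho},\qquad0\le k\le T/\tau.\tag{6.2}$$

Since $\chi\le-\frac14$, we have $\mathcal B_0\le U^{a_0}-2\eta$ for small $\varepsilon$. This is at most $1-\eta$ everywhere, and at most $-1-\eta$ where $n\cdot x<\mathsf u(n)$. The case $k=0$ thus follows from (a) and the hypothesis.

Assume (6.2) for some $k$, and drop the index $k$ and the superscript $a_k$. Let $w$ solve $\mathcal L_Uw=1$ with $w(t_k)=0$. It is bounded on $[t_k,t_{k+1}]$. Since $3U^2-1\le2$, we have $w(t_{k+1})\ge c_0$. Define
$$\psi_1=\phi_1,\qquad\varepsilon^2\psi_2=\varepsilon^2v_2+\gamma\chi+(t-t_k)\nu U'+\beta w .$$
By (4.8) and (4.11), these satisfy the equations of Lemma 6.1(b), with
$$f_1=-\mu\mathsf Pv_1,\qquad\varepsilon^2f_2=\theta\varepsilon^2-2\beta-\varepsilon^2\mu\mathsf Pv_2 .$$
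Moreover,
$$\varepsilon f_1+\varepsilon^2f_2\le\theta\varepsilon^2-2\beta+\varepsilon\mu N+\varepsilon^2\mu N^2\le\theta\varepsilon^2 .$$

The size hypotheses of the lemma hold with $\bar N=C(N+\sqrt\beta/\varepsilon)$ in place of $N$. For small $\eta$ and $\varepsilon$ we have $\varepsilon\bar N\le\frac12$. Applying the lemma around each point of $B_{R-(k+1)\rho}$ gives
$$v(t_{k+1})\ge U+\tau\nu U'+\varepsilon v_1(t_{k+1})+\varepsilon^2v_2(t_{k+1})+\gamma\chi+c_0\beta-C\big(\beta^{3/2}+\varepsilon^{27/10}\big).$$

We have $|\nu|+|\gamma|\lesssim\beta+\varepsilon^2$. Replacing $a_k$ by $a_{k+1}$, which absorbs the term $\tau\nu U'$, costs at most
$$C|\nu|\big(|\nu|+|\gamma|+\varepsilon N+\varepsilon^2\mu^{-1}N^2\big)\lesssim\beta^2+(\beta+\varepsilon^2)\varepsilon^{1/4}.$$
Replacing $\gamma_k$ by $\gamma_{k+1}$ costs at most $c_0\beta/2$, by the choice of $c_1$.

Recall that $\sigma\varepsilon^2/(9\mathsf m)\le\beta\le4\eta$. Choosing first $\eta$ and then $\varepsilon$ small makes all the other errors together smaller than $c_0\beta/2$. This proves (6.2).

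**Step 5: conclusion.** For $k=T/\tau$ we have $R-k\rho\ge R/2$ and $\beta_k=O(\varepsilon^2)$. The excess of $\beta_j$ over its final value has a bounded sum. Therefore
$$a_k=a_0+T\varepsilon^2\big(\mathsf c_{\mu,\kappa}(n)+\mathsf m\theta-\sigma/3\big)-O(1)\ge\frac\sigma{3\varepsilon}-O(1).$$
It follows that $\mathcal B_k=1-o(1)$ on $B_d$, and (c) follows from (6.2). ∎

## Appendix A. Toom's lemma

The following is Toom's argument [Too80], arranged as in [Gac21]. We include the proof because we need its polynomial dependence on the range.

**Lemma A.1.** *Let $\ell_1,\dots,\ell_J$ be linear forms on $\mathbb R^{1+d}$ whose sum is zero. Let $\mathcal A\subset\mathbb Z^{1+d}$ be a finite set containing the origin, with some of its points marked as bad. Suppose that every other point $p\in\mathcal A$ has parents $p^1,\dots,p^J\in\mathcal A$, one time unit earlier, such that for all $i,i',j$,*
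$$\ell_j(p^j)\ge\ell_j(p)+1,\qquad|p^j-p|_\infty\le\Lambda,\qquad\sum_{l}|\ell_l(p^i-p^{i'})|\le2\Lambda .$$
*Then, for some $m\ge1$, there is a connected graph on a subset of $\mathcal A$ that contains the origin, has $m$ bad vertices, and has at most $(1+2\Lambda)(m-1)$ edges. Each edge has length at most $2\Lambda$.*

*Proof.* An *arrow* joins a point to one of its parents. A *fork* joins two parents of the same point. A *$k$-cluster* is a connected component, under arrows, of the points of $\mathcal A$ with time at most $k$. Put $A=1+2\Lambda$.

We prove the following by induction on $k$. Given points $p_1,\dots,p_J$ at time $k$ in one $k$-cluster, called *poles*, there is a connected graph of arrows and forks in that cluster which contains them, has $m\ge1$ bad vertices, and has at most
$$A(m-1)-S\quad\text{edges},\qquad\text{where }S=\sum_j\ell_j(p_j).$$
Taking all poles at the origin proves the lemma.

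If one pole is bad, its cluster is a single point. Then $S=0$ and the claim holds. This case includes the earliest time.

Otherwise, let $q_j$ be the $j$-th parent of $p_j$. The $(k-1)$-clusters containing the $q_j$ are connected to one another through forks at time $k-1$. Choose a minimal tree of $r$ such clusters and $r-1$ forks that connects them.

Give each cluster in this tree $J$ poles. Its $j$-th pole is $q_j$ if it contains $q_j$. Otherwise it is the cluster's endpoint of the fork leading towards $q_j$. By minimality, both ends of every fork are poles.

For each $j$, every fork supplies exactly one $j$-th pole. Since $\sum_j\ell_j=0$, the total contribution of one fork is at least $-2\Lambda$. The sums $S_i$ of the $r$ clusters therefore satisfy
$$\sum_iS_i\ge S+J-2\Lambda(r-1).$$

Join the graphs given by the induction hypothesis with the $r-1$ forks and the $J$ arrows from $p_j$ to $q_j$. The clusters are disjoint, so the resulting graph has $m=\sum_im_i$ bad vertices. Its number of edges is at most
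$$J+(r-1)+A(m-r)-\sum_iS_i\le A(m-1)-S .$$
∎

## Appendix B. Symbolic index

| Symbol | Meaning | Section |
|---|---|---|
| $\varepsilon$, $\kappa$ | noise amplitude, cut-off scale | 1 |
| $Z$, $Y_\varepsilon$, $v$ | model, singular part, remainder | 3.1 |
| $\phi^\pm$ | largest and smallest solutions | 3.3 |
| $U$, $H$, $\mathsf P$, $\mathsf m$ | front, linearisation, zero-mode projection, mobility | 4 |
| $\mathsf c$, $\theta_*$ | front velocity, coexistence threshold | 4.1 |
| $v_1$, $v_2$, $\chi$ | correctors | 4.2 |
| $T$, $R$, $E_n$ | coarse-graining scales, good event | 5.2 |
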